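\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\HD}{HD}

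\begin{document}

\title[Asymptotic Counting for Feigenbaum Julia Sets]{Asymptotic Counting and Minkowski Content\\ for Feigenbaum Julia Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study infinitely renormalizable quadratic-like maps that are hybrid equivalent to a periodic point of renormalization. The Feigenbaum polynomial is the basic example.

We prove that the number of preimages of a point with multiplier at most $e^T$ is asymptotic to $Ce^{\de T}T^{-\beta}$, where $\de$ is the hyperbolic dimension and $\beta$ is $0$, $1/2$ or $3/2$. We also find the exact asymptotics of the area of the $\ep$-neighborhood of the Julia set, and show that the preimages and the area both equidistribute to the conformal measure.

Periodic points of renormalization have $\beta=3/2$. All three values occur in the hybrid class of the Feigenbaum polynomial.

The proofs use complex transfer operators on the renormalization tower to continue the Poincar\'e series to its critical line, where it has either a simple pole or a square root branch point.
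\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Problem and Its Background}
Let $f:U_f\to V_f$ be a quadratic-like map and let $\xi\in V_f$ lie outside its filled Julia set. Each point $y$ with $f^k(y)=\xi$, $k\ge0$, carries the weight
$$
\ell(y):=\log|(f^k)'(y)|.
$$
For a Borel set $B\subset\C$ put
\begin{align*}
N_\xi(B,T)&:=\#\Big\{y\in B\cap\bigcup_{k\ge0}f^{-k}(\xi):\ \ell(y)\le T\Big\},\\
A(B,\ep)&:=\area\{z\in B:\ 0<\dist(z,J(f))<\ep\}.
\end{align*}
The problem is to find the asymptotics of these two functions as $T\to\infty$ and $\ep\to0$. Their rough size is governed by the critical exponent $\de(f)$ of the Poincar\'e series
$$
\Xi(s):=\sum_y e^{-s\ell(y)}.
$$
For expanding non-lattice conformal systems, counts of the first kind are asymptotic to $Ce^{\de T}$, by Lalley \cite{La}. Pollicott and Urba\'nski \cite{PU} extended this to countable alphabets and to parabolic systems. For the second kind of quantity, the Minkowski content, see Kesseb\"ohmer and Kombrink \cite{KK}.

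We solve the problem for \emph{Feigenbaum maps of periodic type}. By this we mean quadratic-like maps $f$ hybrid equivalent to a periodic point $g$ of renormalization. By the work of Sullivan and McMullen \cite{Mc2}, they include all real infinitely renormalizable quadratic polynomials with periodic combinatorics. Their critical point is recurrent, and their Julia sets fill the plane when magnified about it.

The closest earlier work is that of Avila and Lyubich \cite{AL1}. They proved that $\de(f)$ is the hyperbolic dimension. When $J(f)$ has zero area it is also the Hausdorff dimension and, by a theorem of Bishop \cite{Bi}, the Minkowski dimension. They showed that the dimension is smallest at $g$ within the hybrid class, that the Poincar\'e series of $g$ converges at its critical exponent, and that the series of $f$ diverges there if the dimension drops under renormalization. These results determine exponents. They leave open the true order of growth of $N_\xi$ and $A$, and the existence of limits. As far as we know, no asymptotic formula for either function was available for any infinitely renormalizable map.

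\subsection{The Asymptotic Formulae}
Let $f$ and $g$ be as above. Define
$$
\beta(f):=\begin{cases}
0&\text{if }\de(f)>\de(g),\\
1/2&\text{if }\de(f)=\de(g)\text{ and }\Xi(\de(f))=\infty,\\
3/2&\text{if }\de(f)=\de(g)\text{ and }\Xi(\de(f))<\infty.
\end{cases}
$$
One always has $\de(f)\ge\de(g)$, and by Koebe's distortion theorem the alternative does not depend on $\xi$. Write $\de=\de(f)$ and $\beta=\beta(f)$, and let $m_\de$ be the unique $\de$-conformal probability measure on $J(f)$.

\begin{thm}[Counting and Equidistribution of Preimages]\label{A}
Let $f$ be a Feigenbaum map of periodic type and $\xi\in V_f\sm J(f)$. There is $C(\xi)\in(0,\infty)$ such that
$$
\lim_{T\to\infty}\frac{N_\xi(B,T)}{e^{\de T}\,T^{-\beta}}=C(\xi)\,m_\de(B)
$$
for every Borel set $B\subset\C$ with $m_\de(\partial B)=0$.
\end{thm}

The proof has five steps.
\begin{enumerate}
\item We replace $f$ by an induced system which, at each scale about the critical point, applies the renormalization belonging to that scale. Smooth cutoffs take the place of a Markov partition. The inverse branches contract uniformly (Section~\ref{s:chains}).
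\item The scale invariant model of this system has a pressure function of two variables. Its zero set has a nondegenerate turning point (Section~\ref{s:tower}).
\item A Fredholm argument continues $\Xi$ to its critical line. At $s=\de(g)$ the local variable is $\sqrt{s-\de(g)}$ (Section~\ref{s:cont}).
\item A maximum principle excludes non-real singularities and leaves three possibilities for the real one (Section~\ref{s:sing}).
\item A Tauberian theorem gives the formula (Section~\ref{s:mult}).
\end{enumerate}

\begin{thm}[Minkowski Content]\label{B}
Let $f$ be a Feigenbaum map of periodic type. Put
$$
\Lambda(\ep):=\begin{cases}\ep^{2-\de}\,|\log\ep|^{-\beta}&\text{if }\de<2,\\ |\log\ep|^{-1/2}&\text{if }\de=2.\end{cases}
$$
There is $C\in(0,\infty)$ such that
$$
\lim_{\ep\to0}\frac{A(B,\ep)}{\Lambda(\ep)}=C\,m_\de(B)
$$
for every Borel set $B\subset\C$ with $m_\de(\partial B)=0$.
\end{thm}

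Thus $m_\de$ is the normalized local Minkowski content of $J(f)$, and it can be recovered from the Julia set without reference to the dynamics.

Several ingredients have a history. Motion between renormalization levels was treated as a random walk in \cite{BKNS,MS,LS}, and conformal measures on towers appear in \cite[Appendix~B]{AL1}. The exponents $0,1/2,3/2$ are familiar from a random walk on a half-line with a reward at the boundary \cite{Gi}. From \cite{PU} we take the treatment of localized Poincar\'e series as resolvents of complex transfer operators with infinitely many branches, the use of accumulating branches to exclude the lattice case, and the approximation by finitely many initial steps in Section~\ref{s:area}.

\subsection{Examples}
\begin{thm}[All Three Exponents Occur]\label{C}
Every periodic point $g$ of renormalization has $\beta(g)=3/2$. If $\de(g)<2$, then $\beta$ takes each of the values $0$, $1/2$, $3/2$ on the hybrid class of $g$.
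\end{thm}

The existence of maps with $\beta=3/2$ and $\beta=0$ amounts to results of \cite{AL1}. The value $1/2$ is the new case.

Dudko and Sutherland \cite{DS} proved that the Julia sets of the period doubling fixed point and of the Feigenbaum polynomial $z^2-1.401155\ldots$ have Hausdorff dimension less than $2$. So we obtain the following.

\begin{cor}
Let $g$ be the period doubling fixed point and $\de=\HD(J(g))$. Then, for some $C\in(0,\infty)$,
$$
\area\{z:\dist(z,J(g))<\ep\}\sim C\,\ep^{2-\de}|\log\ep|^{-3/2}.
$$
For the Feigenbaum polynomial the same formula holds with its own dimension and constant, and with $3/2$ replaced by one of $0$, $1/2$, $3/2$.
\end{cor}

We do not determine which of the three values belongs to the Feigenbaum polynomial. Theorems~\ref{A} and~\ref{B} make no assumption on the area of $J(f)$. If it is positive, as in \cite{AL2}, then $\de<2$ by \cite{AL1}, and Theorem~\ref{B} gives the second term in the area of the $\ep$-neighborhood.

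\part{The Renormalization Tower}

\section{Feigenbaum Maps of Periodic Type; Preliminaries}\label{s:prel}

Let $g:U\to V$ be a periodic point of renormalization, normalized by $g'(0)=0$ and $g(0)=1$. So $g$ is renormalizable with some period $p\ge2$, not necessarily the least one, and
$$
g(z)=\la^{-1}g^p(\la z)\ \text{ near } J:=J(g),\qquad 0<|\la|<1,\qquad \la J\subset J .
$$
The same holds with $(p^k,\la^k)$ in place of $(p,\la)$. Let $P$ be the closure of the critical orbit. Since $g^{p^n}(0)=\la^n\to0$, we have $g(P)=P$. We use the following two theorems.

\begin{thm}[McMullen]\label{McM}\
\begin{itemize}
\item[(a)] \cite[Theorem 8.1]{Mc1} The filled Julia set of $g$ equals $J$. For every $n$ the sets $g^i(\la^nP)$, $0\le i<p^n$, partition $P$, and those with $i\ne0$ are disjoint from $\la^nJ$.
\item[(b)] \cite[Theorem 8.7]{Mc2} The increasing union $\bigcup_{m\ge0}\la^{-m}J$ is dense in $\C$.
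\item[(c)] \cite[Chapter 9]{Mc2} A hybrid conjugacy $h$ from $g$ to another quadratic-like map satisfies $h(z)=h(0)+cz+O(|z|^{1+\alpha})$ at the critical point, for some $c\neq0$ and $\alpha>0$.
\end{itemize}
\end{thm}

\begin{thm}[Avila--Lyubich \cite{AL1}; uniqueness is due to Prado \cite{Pr}]\label{AL}
For $f$ in the hybrid class of $g$, the exponent $\de(f)$ equals the hyperbolic dimension of $J(f)$. In particular $0<\de(f)\le2$. There is a unique $\de(f)$-conformal probability measure on $J(f)$. The supremum of $\de(f)$ over the hybrid class is $2$.
\end{thm}

We now make several choices. Let $P_i:=g^i(\la P)$ for $0<i<p$. The set $\hat P:=\bigcup_m\la^{-m}P$ is the disjoint union of $\{0\}$ and the compact sets $\la^nP_i$, $n\in\Z$. Those with $n<0$ miss $J$ and tend to infinity. So we may shrink $U,V$ to smooth Jordan domains with
\begin{equation}\label{unbr}
\hat P\cap V=P .
\end{equation}

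Let $f$ be hybrid equivalent to $g$. Shrink $V_f$ slightly, keeping the base point inside, to make its boundary smooth. By the proof of the Straightening Theorem \cite{DH}, a hybrid conjugacy can be chosen as a quasiconformal map $h:\C\to\C$ with $h(U)=U_f$, $h(V)=V_f$ and $h\circ g=f\circ h$ on $U$. After an affine change of coordinate, $h(z)=z+O(|z|^{1+\alpha})$. We work in the plane of $g$. Thus from now on $\xi\in V\sm J$, and $\ell(y)=\log|(f^k)'(h(y))|$ when $g^k(y)=\xi$.

Fix a closed Jordan disc $X\subset V$ whose interior contains $\overline U$ and $\xi$. Put
$$
X^*:=X\sm\{0\},\qquad J^*:=J\sm\{0\},\qquad F:=X\sm g^{-1}(X).
$$
Fix a zero $x_*\in J^*$ of $g$, and a smooth function $0\le\chi\le1$, compactly supported in $U$ and equal to $1$ on $g^{-1}(X)$. Finally replace $(p,\la)$ by a power, so that $\la\overline V$ lies in the interior of $g^{-1}(X)$ and misses $x_*$ and the finite forward orbit of $\xi$. The sets $P_i$ now refer to the new $p$. The set $\hat P$ is unchanged.

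For $n\in\Z$ let
$$
g_n(z):=\la^ng(\la^{-n}z),\qquad g_n:\la^nU\to\la^nV .
$$
These maps form the \emph{tower} of $g$. The map $g_1$ and the restriction of $g^p$ to the central component of $g^{-p}(\la V)$ are proper maps onto $\la V$ which agree near $0$. Hence they have the same domain and coincide. By scaling, $g_{n+1}=g_n^p$ on all of $\la^{n+1}U$.

For $n\ge0$ and $y\in\la^nU\sm\{0\}$ let
$$
\varphi_n(y):=\log|(f^{p^n})'(h(y))|-\log|g_n'(y)| .
$$

\begin{lem}\label{weights}
There are $\alpha,\gamma\in(0,1)$ such that on each compact subset of $U\sm\{0\}$ the function $\varphi_n(\la^n\,\cdot)$ has $\gamma$-H\"older norm $O(|\la|^{\alpha n})$.
\end{lem}

\begin{proof}
Let $h_n(z)=\la^{-n}h(\la^nz)$ and $f_n=h_n\circ g\circ h_n^{-1}$. Then $\varphi_n(\la^ny)=\log|f_n'(h_n(y))/g'(y)|$. The maps $h_n$ tend to the identity exponentially fast, uniformly on $V$. So the holomorphic maps $f_n$ and their derivatives converge exponentially fast to those of $g$ on compact subsets of $U$. This gives the estimate in the supremum norm. The $h_n$ are uniformly quasiconformal, hence uniformly H\"older on $V$, so our functions are bounded in some H\"older norm. Interpolation finishes the proof.
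\end{proof}

\section{The Induced System; Contraction and Connecting Lemmas}\label{s:chains}

Let $\chi_n(z)=\chi(\la^{-n}z)$ and $w_n=\chi_n-\chi_{n+1}\ge0$. Then $\sum_{n\in\Z}w_n=1$ on $\C^*$ and $\sum_{n\ge0}w_n=1$ on $g^{-1}(X)\sm\{0\}$. Also $w_0=1$ near $x_*$. The set $S:=\supp w_0$ is a compact subset of $U\sm\la J$. Fix a compact neighborhood $S'$ of $S$ in $U\sm\la J$.

We give $\C^*$ the metric $d$ with length element $|dz|/|z|$, and denote its balls by $\Delta(z,r)$. Lipschitz and H\"older conditions on $\C^*$ refer to $d$.

\begin{dfn}
A \emph{chain} of length $N\ge0$ from $z_0$ to $z_N$ consists of points $z_0,\dots,z_N\in\C^*$ and \emph{levels} $n_1,\dots,n_N\in\Z$ such that
$$
z_j\in\la^{n_j}S,\qquad g_{n_j}(z_j)=z_{j-1}.
$$
Its weight is $W=\prod_jw_{n_j}(z_j)$, and it is \emph{positive} if $W>0$. We write $\Phi_j$ for the local inverse of $g_{n_1}\circ\dots\circ g_{n_j}$ sending $z_0$ to $z_j$. A chain is \emph{inner} if $z_0\in X^*$ and all levels are nonnegative. For an inner chain we put
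$$
\ell_j:=\sum_{i=1}^j\big(\log|g_{n_i}'(z_i)|+\varphi_{n_i}(z_i)\big).
$$
Thus $e^{\ell_j}$ is the modulus of the derivative of the corresponding iterate of $f$ at $h(z_j)$.
\end{dfn}

Since $g'\ne0$ on the compact set $S$, there are $r_1,C_1$ such that for every chain of length one
\begin{equation}\label{onestep}
|z_0|\le C_1|z_1|,\quad\text{and}\quad \Phi_1:\Delta(z_0,r_1)\to\la^{n_1}S'\text{ is univalent and $C_1$-Lipschitz.}
\end{equation}

\begin{lem}[Uniform Contraction]\label{contr}
There are $r,C>0$ and $\theta\in(0,1)$ such that, for every chain of length $N\ge1$, the branch $\Phi_N$ extends to a univalent $C\theta^N$-Lipschitz map $\Delta(z_0,r)\to\la^{n_N}S'$.
\end{lem}

\begin{proof}
We use the following consequence of Koebe's theorem in logarithmic coordinates. For $r'\le1$, a univalent map $\Delta(x,r')\to\C^*$ is $(C/r')$-Lipschitz on $\Delta(x,r'/2)$.

\emph{Step 1: the postcritical set.} The set $P':=(S'\cap g^{-1}(P))\sm P$ has positive distance from $\hat P$. Otherwise, by \eqref{unbr}, a sequence $x_k\in P'$ converges to a point of some $P_i$. The set $g(P_i)$ is open in $P$, so $g(x_k)\in g(P_i)$ for large $k$. Since $g^p$ has degree two on $\la U$, the map $g$ is injective on the neighborhood $g^i(\la U)$ of $P_i$. Hence $x_k\in P_i$, a contradiction. So there is $r_2\in(0,1/2)$ with
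$$
\Delta(x,r_2)\cap\hat P\subset P_i\ \ (x\in P_i),\qquad \Delta(x,r_2)\cap\hat P=\emptyset\ \ (x\in P').
$$

For $x\in\la^mP_i$ with $m\ge0$, put $\tau(x)=ip^m$. By Theorem~\ref{McM}(a), $g^t(0)\in\la^mP_i$ forces $t\equiv ip^m\pmod{p^{m+1}}$. Therefore
\begin{equation}\label{tau1}
g^t(0)\notin\Delta(x,r_2)\qquad\text{for }0\le t<\tau(x).
\end{equation}
The map $g_m$ sends $\la^mP_i$ to $\la^mP_{i+1}$ if $i<p-1$, and to $\la^{m+1}P$ if $i=p-1$. Therefore
\begin{equation}\label{tau2}
\tau(g_m(x))\ge\tau(x)+p^m\qquad\text{if }x\in\la^mP_i\text{ and }g_m(x)\ne0 .
\end{equation}

\emph{Step 2: univalence.} We show that for a small $r$, independent of the chain, $\Phi_N$ extends univalently and without zeros to $\Delta:=\Delta(z_0,r)$. After scaling by a power of $\la$, all levels are nonnegative and all the balls $\Delta(z_j,1)$ lie in $V$. Then $\Phi_j$ is a branch of $g^{-t_j}$, where $t_j=p^{n_1}+\dots+p^{n_j}$. A branch of $g^{-t}$ extends univalently and without zeros to any simply connected domain in $V$ which avoids $0,g(0),\dots,g^t(0)$. So we may assume that $\Delta$ contains a point $x_0\in P$.

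Let $k\le N$ be maximal such that, for $1\le j\le k$, the branch $\Phi_j$ is defined on $\Delta$ and $x_j:=\Phi_j(x_0)\in P\cap\la^{n_j}S'$. Each such $x_j$ lies in some $\la^{n_j}P_i$, so \eqref{tau2} gives $\tau(x_0)>t_k$. By \eqref{tau1}, $\Phi_k$ extends univalently and without zeros to $\Delta(x_0,r_2)$. In particular it is uniformly Lipschitz on $\Delta$.

If $k=N$ we are done. Otherwise let $n=n_{k+1}$. If $r$ is small, \eqref{onestep} shows that $\Phi_{k+1}$ is univalent on $\Delta$, with image in $\la^nS'$ of diameter less than $r_2$. The point $x_{k+1}=\Phi_{k+1}(x_0)$ is not in $P$, while $g_n(x_{k+1})=x_k\in P\cap\la^nV=\la^nP$. Thus $x_{k+1}\in\la^nP'$, and $\Phi_{k+1}(\Delta)$ misses $P$. All further pullbacks are then univalent and omit $0$.

\emph{Step 3: contraction.} Decrease $r$ so that all $\Phi_j$ are uniformly Lipschitz on $\Delta$ and $\Phi_j(\Delta)\subset\la^{n_j}S'$. Let $M_N$ be the supremum of $|z_0\Phi_N'(z_0)/z_N|$ over chains of length $N$. This sequence is submultiplicative, so by Koebe's distortion theorem it suffices to prove $M_N\to0$.

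Suppose that $|z_0\Phi_N'(z_0)/z_N|\ge\eta>0$, and scale so that $n_N=0$. Then $\Phi_N(\Delta)$ contains a ball of radius $c\eta$ centered in $S$. Preimages of $0$ are dense in $J$. So by Theorem~\ref{McM}(b) and compactness of $S$, there are $m,K$, depending only on $\eta$, such that this ball contains a point $y\in\la^{-m}J$ with $g_{-m}^k(y)=0$ for some $k\le K$.

Put $y_N=y$ and $y_{j-1}=g_{n_j}(y_j)$. Then $y_j\in\la^{n_j}S'$, and so $y_j\notin\la^{n_j+1}J$. If $y_j\in\la^{-m}J$, it follows that $n_j\ge-m$. Hence $g_{n_j}$ is an iterate of $g_{-m}$ and $y_{j-1}\in\la^{-m}J$. By induction, $\Phi_N^{-1}=g_{-m}^t$ near $y$, with $t\ge N$. This map is not critical at $y$, so $N\le t\le K$.
\end{proof}

\begin{lem}\label{inner}
After increasing $C$ and $\theta<1$, every inner chain satisfies
\begin{equation}\label{inner1}
d(z_N,J^*)\le C\theta^N\qquad\text{and}\qquad e^{-\ell_N}\le C\theta^N|z_N/z_0| .
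\end{equation}
\end{lem}

\begin{proof}
By Theorem~\ref{McM}(b), all nonzero points close to $0$ are within $d$-distance $r$ of $J^*$. The sets $g^{-k}(X)$ decrease to $J$. So for some fixed $k$ all nonzero points of $g^{-k}(X)$, in particular $z_k$, are within distance $r$ of $J^*$. Apply Lemma~\ref{contr} to the rest of the chain and use backward invariance of $J$. This gives the first bound.

The maps $h^{\pm1}$ are quasiconformal and fix $0$, so they are uniformly H\"older for $d$ at scales at most one. Hence the holomorphic map $h\circ\Phi_N\circ h^{-1}$ sends a ball of fixed radius about $h(z_0)$ to a set of exponentially small diameter. Cauchy's estimate and the relation $|h(z)|\asymp|z|$ on $X$ give the second bound.
\end{proof}

Call $x\in X\sm J$ \emph{good} if its forward orbit under $g$, including $x$, misses $\la V$. The point $\xi$ and all points of $F$ are good.

\begin{lem}[Connecting Lemma]\label{conn}\
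\begin{itemize}
\item[(a)] Let $y\ne0$ be an iterated preimage of $0$ under $g_{-m}$. There is a finite sequence of levels $\ge-m$ such that every $z\ne0$ close to $0$ starts a chain with these levels. Its weight is bounded below, and its end point tends to $y$ as $z\to0$.
\item[(b)] Let $x$ be good and $g^k(y)=x$. The inner chains from $x$ to $y$ have total weight one.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $g_{-m}^k(y)=0$, and choose $n$ with $w_n(y)>0$. As in Step~3 above, $n\ge-m$. Since $g_n'(y)\ne0$, we have $p^{n+m}\le k$. Repeating this with $g_n(y)$, we reach $0$ after finitely many steps. The composition of these steps is a local diffeomorphism at $y$, and the weights are continuous.

(b) We use induction on $k$. For $k=0$ there is only the trivial chain, because $x$ is not periodic. For $k\ge1$ we have $\sum_{n\ge0}w_n(y)=1$. If $w_n(y)>0$ and $n\geq1$, then $g^{p^n}(y)\in\la V$, and so $p^n<k$ because $x$ is good. Thus the inductive hypothesis applies to $g_n(y)$ whenever $n\ge 0$ and $w_n(y)>0$.
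\end{proof}

\section{Complex Transfer Operators on the Tower; Spectrum and Pressure}\label{s:tower}

For $a\in\R$ and a function $u$ on $Y=\C^*$ or $Y=X^*$, let $|u|_a=\sup|z|^a|u(z)|$. Let $\|u\|_a$ be the sum of $|u|_a$ and the $\gamma$-H\"older seminorm of $|z|^au$. The corresponding Banach space is $B_a(Y)$. We abbreviate $B_a:=B_a(X^*)$; these spaces increase with $a$. For $s\in\C$ define
\begin{align*}
\cT_su(z)&:=\sum_{n\in\Z}\ \sum_{g_n(y)=z}w_n(y)\,|g_n'(y)|^{-s}\,u(y),&&z\in\C^*,\\
\cM_su(z)&:=\sum_{n\ge0}\ \sum_{g_n(y)=z}w_n(y)\,|g_n'(y)|^{-s}e^{-s\varphi_n(y)}\,u(y),&&z\in X^*.
\end{align*}
Let $\cM^0_s$ be the operator $\cM_s$ for $f=g$, that is, for $\varphi_n=0$. Note that $\cM_s^Nu(z)$ is the sum of $We^{-s\ell_N}u(z_N)$ over the inner chains of length $N$ from $z$.

\begin{lem}\label{LY}
Let $a>0$, and let $\mathcal A$ be $\cT$ or $\cM$. Then $\mathcal A_s$ is bounded on $B_a(Y)$ and entire in $s$. For $\sigma=\re s$,
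\begin{equation}\label{LY1}
\|\mathcal A_s^Nu\|_a\le C\theta^{\gamma N}|\mathcal A_\sigma^N|_a\|u\|_a+C_{N,s}|u|_a ,
\end{equation}
where $|\mathcal A^N_\sigma|_a$ is the operator norm for $|\cdot|_a$. If $a>\alpha$, then $\cM_s-\cM_s^0$ is an entire family of bounded operators from $B_a$ to $B_{a-\alpha}$.
\end{lem}

\begin{proof}
Put $\tilde u=|z|^au$. On small balls, $|z|^a\mathcal A_s^Nu=\sum_\Phi K_\Phi\cdot\tilde u\circ\Phi$, where $\Phi$ runs over the branches of chains of length $N$.

For $N=1$ there are at most two branches of level $n$, and only levels with $|\la|^n\ge|z|/C$ occur. The local H\"older norm of $K_\Phi$ is $O(|z/\la^n|^a)$, which is summable. This proves boundedness and holomorphy. By Lemma~\ref{weights}, the level $n$ term of $\cM_s-\cM_s^0$ has the additional factor $|\la|^{\alpha n}$, which proves the last assertion.

For fixed $N$, the H\"older norms of the $K_\Phi$ are likewise summable on balls of some radius $r_N$. Pairs with $d(z,z')\ge r_N$ contribute only to the last term of \eqref{LY1}. For the other pairs write the increment as
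$$
\sum_\Phi K_\Phi(z)\big(\tilde u(\Phi z)-\tilde u(\Phi z')\big)+\sum_\Phi\big(K_\Phi(z)-K_\Phi(z')\big)\tilde u(\Phi z').
$$
Now use Lemma~\ref{contr} and $\sum_\Phi|K_\Phi(z)|\le|\mathcal A_\sigma^N|_a$.
\end{proof}

The operator $\cT_s$ commutes with scaling by $\la$. Let $\TT=\C^*/\la^\Z$. For $\re a>0$, the formula
$$
L_{s,a}v:=|z|^a\,\cT_s(|z|^{-a}v)
$$
therefore defines a holomorphic family of operators on $C^\gamma(\TT)$. Put $\omega=2\pi/|\log|\la||$. The operators $L_{s,a}$ and $L_{s,a+i\omega}$ are conjugate. For real parameters define the \emph{pressure}
$$
\cP(s,a):=\lim_{N\to\infty}\frac1N\log\|L_{s,a}^N1\|_\infty .
$$

\begin{prop}\label{PF}\
\begin{itemize}
\item[(a)] For real $s$ and $a>0$, the number $e^{\cP(s,a)}$ is an algebraically simple isolated eigenvalue of $L_{s,a}$, with a strictly positive eigenfunction $e_{s,a}$.
\item[(b)] The spectral radius of $L_{s,a}$ is at most $e^{\cP(\re s,\re a)}$. Equality holds only if $s\in\R$ and $\im a\in\omega\Z$.
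\end{itemize}
\end{prop}

\begin{proof}
By \eqref{LY1} and Hennion's theorem \cite{He}, the essential spectral radius is at most $\theta^\gamma e^{\cP(\re s,\re a)}$. Eigenvalues have modulus at most $e^{\cP(\re s,\re a)}$.

Suppose the parameters are real. Every $z$ has a preimage near $\la^nx_*$ at each sufficiently negative level $n$, so $L_{s,a}1>0$. Every open set contains a point $y$ as in Lemma~\ref{conn}(a), and every punctured neighborhood of $0$ projects onto $\TT$. So each continuous $v\ge0$, $v\neq0$, has a strictly positive iterate. The Krein--Rutman theorem now gives (a), together with an eigenmeasure of full support.

Suppose equality holds in (b), and take an eigenfunction $v$ whose eigenvalue has maximal modulus. Integrating the triangle inequality against the eigenmeasure shows that it is an equality everywhere. In particular $|v|$ is a positive eigenfunction for the real parts of the parameters. Let $\Theta:\C^*\to S^1$ be the argument of $|z|^{-a}v$. Then, for a constant $\zeta$,
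$$
\Theta(g(y))=\zeta\,|g'(y)|^{-i\im s}\,\Theta(y)\qquad\text{for $y\ne x_*$ near $x_*$.}
$$
Letting $y\to x_*$ shows that $\Theta$ has a limit at $0$. But $\Theta(\la z)=|\la|^{-i\im a}\Theta(z)$. Hence $\im a\in\omega\Z$ and $\Theta$ is constant. Then $|g'|^{i\im s}$ is constant on an open set, so $\im s=0$.
\end{proof}

By perturbation theory \cite{Ka}, $\cP$ and a normalized $e_{s,a}$ extend holomorphically near real parameters.

\begin{prop}[The Turning Point]\label{turn}
For $t\ge0$ we have $\cP(s+t,a+t)\le\cP(s,a)+t\log\theta$. There are $\de_*\in\R$ and $a_*>0$ such that, at $(\de_*,a_*)$,
$$
\cP=0,\qquad\partial_a\cP=0,\qquad\partial_a^2\cP>0,\qquad\partial_s\cP<0 .
$$
\end{prop}

\begin{proof}
Adding $t$ to both parameters multiplies the contribution of a chain by $|z_0\Phi_N'(z_0)/z_N|^t$. So the inequality follows from Lemma~\ref{contr}. By H\"older's inequality, $\cP$ is convex.

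Fix $s$. The preimages near the points $\la^nx_*$ give $L_{s,a}1\ge c\sum_{j\ge j_0}|\la|^{ja}$ for $a\le1$. Hence $\cP\to\infty$ as $a\to0$.

Next, every $z$ starts a positive chain which ends in $\la^jF$ for some $j$, by the proof of Proposition~\ref{PF}. The preimages of a point of $F$ accumulate at $0$. So by Lemma~\ref{conn}(b) and scaling, this chain can be prolonged to a positive chain ending at a point of modulus less than $|z|/2$. Compactness of $\TT$ gives $N_0$ and $c>0$, independent of $a$, with $\sum_{N=1}^{N_0}L_{s,a}^N1\ge c2^a$. Integrating against the eigenmeasure shows that $\cP\to\infty$ as $a\to\infty$.

Thus $\min_a\cP(s,a)$ is attained. It is a convex function of $s$ with slope at most $\log\theta$, so it has a zero $\de_*$. Let $a_*$ be a minimizer for $s=\de_*$. There $\partial_a\cP=0$, and so $\partial_s\cP\le\log\theta<0$.

For the second derivative put
\begin{equation}\label{psi}
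\psi_a:=|z|^{-a}e_{\de_*,a},\qquad\psi:=\psi_{a_*},\qquad\dot\psi:=\partial_a\psi_a|_{a=a_*}.
\end{equation}
Then $\eta:=\dot\psi/\psi=\log(1/|z|)+O(1)$, and $\eta_2:=\partial_a^2\log\psi_a|_{a=a_*}$ is a function on $\TT$. Consider the Markov operator $Qu=\psi^{-1}\cT_{\de_*}(\psi u)$. Differentiating $\cT_{\de_*}\psi_a=e^{\cP(\de_*,a)}\psi_a$ once and twice gives
$$
Q\eta=\eta,\qquad Q(\eta^2)-(Q\eta)^2=\partial_a^2\cP+\eta_2-Q\eta_2 .
$$
The left side of the second identity is a variance. It is positive everywhere, since $\eta$ is unbounded on the preimages near the points $\la^nx_*$. At a minimum of $\eta_2$ we have $\eta_2\le Q\eta_2$. So $\partial_a^2\cP>0$.
\end{proof}

Near $(\de_*,a_*)$, the complex solutions of $\cP(s,a)=0$ therefore form a curve
\begin{equation}\label{curve}
s=\mathsf s(a)=\de_*+c_*(a-a_*)^2+\dots,\qquad c_*>0 .
\end{equation}
By convexity, $\cP(\de_*,b)>0$ for all positive $b\neq a_*$.

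To invert $I-\cT_s$ we use Fourier series in the scale. Put
$$
\hat u(a)(z):=\sum_{j\in\Z}|\la^jz|^au(\la^jz).
$$
Call $b>0$ \emph{regular} for $s$ if $I-L_{s,a}$ is invertible whenever $\re a=b$.

\begin{lem}\label{floquet}
If $b$ is regular for $s$, then $I-\cT_s$ has a bounded inverse $G_b$ on $B_b(\C^*)$. Let $b<b'$ both be regular, let $(I-L_{s,a})^{-1}$ be meromorphic in the strip $b<\re a<b'$, and let $u\in B_b(\C^*)\cap B_{b'}(\C^*)$. Then $G_{b'}u-G_bu$ equals $2\pi/\omega$ times the sum of the residues of
$$
a\longmapsto|z|^{-a}(I-L_{s,a})^{-1}\hat u(a)
$$
in that strip, taken modulo $i\omega$.
\end{lem}

\begin{proof}
By periodicity and compactness, all points of some interval $[b-\eta,b+\eta]$ are regular. For $u\in B_{b-\eta}(\C^*)\cap B_{b+\eta}(\C^*)$ define
$$
G_bu:=\frac1{i\omega}\int_b^{b+i\omega}|z|^{-a}(I-L_{s,a})^{-1}\hat u(a)\,da .
$$
The mean of $|z|^{-a}\hat u(a)$ over this segment is $u$, and $\widehat{\cT_su}(a)=L_{s,a}\hat u(a)$. So $(I-\cT_s)G_bu=G_b(I-\cT_s)u=u$.

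The integrand is $i\omega$-periodic, so the segment can be moved horizontally. For $u\in B_b(\C^*)$, apply the formula to $w_ku$ and move the segment to $\re a=b\pm\eta$. This shows that $|z|^bG_b(w_ku)$ has H\"older norm $O(|\la|^{\eta|n-k|}\|u\|_b)$ on the annulus $|z|\asymp|\la|^n$. Hence $G_bu:=\sum_kG_b(w_ku)$ defines a bounded operator on $B_b(\C^*)$. The operator $\cT_s$ satisfies an off-diagonal estimate of the same kind, so both inverse identities survive summation over $k$. The last assertion is the residue theorem for each $w_ku$, summed over $k$.
\end{proof}

\part{Poincar\'e Series and Asymptotic Counting}

\section{Localized Poincar\'e Series; Continuation to the Critical Line}\label{s:cont}

Decrease $\alpha$ so that $\alpha<a_*/2$. For real $\sigma$ and $a>0$ let
$$
\rho(\sigma,a):=\lim_{N\to\infty}|\cM_\sigma^N|_a^{1/N}.
$$
This number is positive, because a fixed point of $g$ carries a constant positive chain. Also $\log\rho$ is convex, so $\rho$ is continuous. By \eqref{inner1}, $\rho(\sigma+t,a+t)\le\theta^t\rho(\sigma,a)$ for $t\ge0$. Let $t_0$ be the least $t\ge0$ with $\rho(\de_*+t,a_*+t)\le1$, and put
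$$
\de:=\de_*+t_0,\qquad \bar a:=a_*+t_0 .
$$
We shall see in Corollary~\ref{ident} that $\de=\de(f)$ and $\de_*=\de(g)$.

If $\re s=\de+t$ with $t>0$, then by \eqref{LY1} the series
$$
R(s):=\sum_{N\ge0}\cM_s^N=(I-\cM_s)^{-1}
$$
converges on $B_{\bar a+t}$. For real $s$ it is a positive operator. Lemma~\ref{conn}(b) identifies it with the localized Poincar\'e series:
\begin{equation}\label{poincare}
R(s)u(\xi)=\sum_{k\ge0}\ \sum_{g^k(y)=\xi}e^{-s\ell(y)}u(y).
\end{equation}
In particular $\de\ge\de(f)>0$.

Let $\re s_0=\de$. We introduce a local parameter $\ka$ and operators $\cF(\ka)$.
\begin{itemize}
\item If $s_0\ne\de_*$, put $s=s_0+\ka$ and $\cF(\ka)=I-\cM_s:B_b\to B_b$.
\item If $s_0=\de_*$, put $a=a_*-\ka$, $s=\mathsf s(a)$ and $\psi^\ka=|z|^{-a}e_{s,a}$. Define
$$
\cF(\ka):\C\oplus B_b\to B_b,\qquad (c,v)\mapsto(I-\cM_s)(c\psi^\ka+v).
$$
\end{itemize}
In the second case $\bar a=a_*$ and $\psi^\ka=\psi-\ka\dot\psi+O(\ka^2)$.

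\begin{prop}\label{fred}
Let $\ep>0$ be small enough, $b^+=\bar a+\ep$ and $b\in(\bar a-\ep,\bar a)$. Then $\cF$ is holomorphic near $0$, the operator $\cF(0)$ is Fredholm of index zero, and $\cF^{-1}$ is meromorphic near $0$. If $s_0\ne\de_*$, this also holds for $b=\bar a$, and the kernel of $\cF(0)$ does not depend on $b$.
\end{prop}

\begin{proof}
Take $\ep<\alpha/2$ with $\theta^\gamma\rho(\de,b^+)<1$.

We first locate the poles of $(I-L_{s,a})^{-1}$ in the strip $|\re a-\bar a|\le\ep$, for small $\ep$ and $s$ near $s_0$. If $\de>\de_*$ there are none, since $\cP(\de,\bar a)<0$. If $\de=\de_*$ and $s_0$ is not real, there are none by Proposition~\ref{PF}(b). If $s_0=\de_*$, Proposition~\ref{PF} shows that, modulo $i\omega$, they are the two roots of $\mathsf s(a)=s$ near $a_*$. In all cases $b$ is regular for $s$ near $s_0$.

For $s_0=\de_*$ we must check that $\cF$ takes values in $B_b$. Since $\cT_s\psi^\ka=\psi^\ka$, we have
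$$
(I-\cM_s)\psi^\ka=(\cT_s-\cM^0_s)\psi^\ka+(\cM_s^0-\cM_s)\psi^\ka .
$$
The first term collects the negative levels and lies in $B_0$. The second lies in $B_{b^+-\alpha}\subset B_b$. Both are holomorphic in $\ka$.

\emph{Step 1: $\cF(0)$ is semi-Fredholm.} For $v\in B_{b^+}$,
\begin{equation}\label{comm}
(I-\cT_s)(\chi v)=\chi\,(I-\cM_s)v+E_sv,\qquad E_sv:=\chi\cM_sv-\cT_s(\chi v).
\end{equation}
In $\chi\cM_s^0v-\cT_s(\chi v)$ the levels $n\ge1$ cancel, because $\chi=1$ on $\la V$. The levels $n\le-2$ vanish. The two remaining levels give a function in $B_0(\C^*)$ with bounded support. By Lemma~\ref{LY}, $E_s$ is therefore bounded from $B_{b^+}$ to $B_b(\C^*)$, and its values have bounded support.

Now let $v\in B_b$ and $u=(I-\cM_{s_0})v$. Lemma~\ref{floquet} and \eqref{comm} give $\|v\|_b\le C\|u\|_b+C\|v\|_{b^+}$. By \eqref{LY1} and the choice of $\ep$, there is $N$ with $\|\cM_{s_0}^Nv\|_{b^+}\le\frac12\|v\|_{b^+}+C|v|_{b^+}$. Since $v=\cM_{s_0}^Nv+\sum_{j<N}\cM_{s_0}^ju$, we conclude that
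$$
\|v\|_b\le C\|(I-\cM_{s_0})v\|_b+C|v|_{b^+} .
$$
The unit ball of $B_b$ is precompact for $|\cdot|_{b^+}$, by the Arzel\`a--Ascoli theorem. So $I-\cM_{s_0}$ has closed range and finite dimensional kernel on $B_b$. The same then holds for $\cF(0)$.

\emph{Step 2: $\cF(\ka)$ is invertible for small real $\ka>0$.} Let $t=\re s-\de>0$ and $b'=\bar a+t$. Injectivity follows from that of $I-\cM_s$ on $B_{b'}$, together with $\psi^\ka\notin B_b$ when $s_0=\de_*$.

For surjectivity let $u\in B_b$ and $v=R(s)u\in B_{b'}$. If $s_0\ne\de_*$, there is no pole with $b\le\re a\le b'$. If $s_0=\de_*$, the poles are $a_*-\ka$ and $a_*+\ka+O(\ka^2)$, while $t=O(\ka^2)$. So only the first lies in that strip. It is simple, and its residue has range $\C e_{s,a_*-\ka}$. In both cases $b'$ is regular, and \eqref{comm} gives $\chi v=G_{b'}(\chi u+E_sv)$. By Lemma~\ref{floquet}, $v\in B_b$ in the first case and $v\in\C\psi^\ka+B_b$ in the second. This proves surjectivity.

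\emph{Step 3.} The index is locally constant on semi-Fredholm operators \cite[Chapter IV]{Ka}. So $\cF(\ka)$ is Fredholm of index zero near $0$, and the analytic Fredholm theorem applies. When $s_0\ne\de_*$, the argument of Step~2 with $s=s_0$ and $u=0$ shows that an element of the kernel in $B_{\bar a}$ lies in every $B_b$ under consideration.
\end{proof}

Consequently, as operators from $B_b$ to $B_{b^+}$,
\begin{equation}\label{laurent}
R(s)=\sum_{j\ge-k}R_j\ka^j,\qquad R_{-k}\ne0 .
\end{equation}
Here $k\ge0$, and $k=0$ if and only if $\cF(0)$ is injective. The coefficients for different $b$ are restrictions of one another.

\section{Localized Poincar\'e Series; the Three Singularities}\label{s:sing}

In this section \eqref{laurent} refers to $s_0=\de$, and $\cM=\cM_\de$. We call $u\in B_{b^+}$ \emph{harmonic} if $\cM u=u$, and \emph{subharmonic} if $u$ is real and $u\le\cM u$.

\begin{lem}\label{harm}\
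\begin{itemize}
\item[(a)] A subharmonic function $u\ge0$ which vanishes on $J^*$ is zero.
\item[(b)] Let $Y=J^*$ or $Y=X^*$. If $u\ge0$ is not identically zero on $J^*$ and $u=\cM u$ on $Y$, then $u$ is bounded away from zero on $Y$ near $0$. If $Y=X^*$, then also $u>0$ at all good points.
\item[(c)] If $\pm R_j$ is a nonzero positive operator, then $R_j1\ne0$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By \eqref{inner1}, $u(z_N)\le C\theta^{\gamma N}|z_N|^{-b^+}$ at the end of every inner chain of length $N$. So $|u|_{b^+}\le C\theta^{\gamma N}|\cM^N|_{b^+}\to0$.

(b) The function $u$ is positive at some iterated preimage of $0$. Apply Lemma~\ref{conn}(a) with $m=0$, noting that inner chains from $Y$ stay in $Y$. The function $u$ is also positive at some iterated preimage of each good point, and then Lemma~\ref{conn}(b) applies.

(c) If $R_j1=0$, then by positivity $R_j$ kills all bounded functions in $B_b$. For $u\in B_b$ and $b<b'<\bar a$ we have $(1-\chi_n)u\to u$ in $B_{b'}$, and $R_j$ is bounded on $B_{b'}$. So $R_ju=0$.
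\end{proof}

\begin{lem}[Maximum Principle]\label{max}
Let $u\in B_b$ be nonnegative and subharmonic. Then $u=\cM u$ on $J^*$. Consequently either $u=0$, or $u$ is bounded away from zero on $J^*$ near $0$.
\end{lem}

\begin{proof}
Define a positive functional on $B_b$ by
$$
\nu_0(v):=R_{-k}v(\xi)=\lim_{\ka\downarrow0}\ka^kR(s)v(\xi).
$$
If $k=0$, then $\nu_0(1)\ge1$. If $k\ge1$, then $R_{-k}$ is positive and has harmonic range, so $\nu_0(1)>0$ by Lemma~\ref{harm}.

Let $v\ge0$ be at least $c>0$ on an open set $O$ which meets $J$. For some $j$, every point of $X$ has a preimage under $g^j$ in $O$. The derivative of $f^j$ is bounded on $h(g^{-j}(X))$. So \eqref{poincare} gives $R(s)v(\xi)\ge c'R(s)1(\xi)$ for real $s>\de$ near $\de$. Hence $\nu_0(v)>0$.

The identity $R(s)(I-\cM_s)u=u$ gives $\nu_0(u-\cM u)\ge0$. So the nonnegative function $\cM u-u$ vanishes on $J^*$. The last assertion follows from Lemma~\ref{harm}(a) and (b).
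\end{proof}

The positive and negative parts of a real harmonic function are subharmonic. They cannot both be positive on $J^*$ near $0$. Therefore
\begin{equation}\label{sign}
\text{every real harmonic function in $B_b$ has constant sign.}
\end{equation}
In particular, the harmonic functions in $B_b$ form a space of dimension at most one.

\begin{prop}\label{nonreal}
$R(s)$ continues holomorphically to every point $s_0=\de+it$ with $t\ne0$.
\end{prop}

\begin{proof}
Take $b$ so close to $\bar a$ that Proposition~\ref{fred} applies at both $s_0$ and $\de$. Suppose that $\cM_{s_0}u=u$ with $0\ne u\in B_b$. Then $|u|$ is subharmonic. By Lemma~\ref{max}, the triangle inequality for $\cM_{s_0}u$ is an equality on $J^*$, and $\Theta=u/|u|$ is defined on $J^*$ near $0$. Hence, for large $n$,
$$
\Theta(g_n(y))=|g_n'(y)|^{-it}e^{-it\varphi_n(y)}\Theta(y)\qquad\text{if }y\in J,\ w_n(y)>0,\ g_n(y)\ne0 .
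$$
First fix $n$ and let $y\to\la^nx_*$. Every point of $J$ near $0$ is the image of such a $y$, so $\Theta$ has a limit at $0$ along $J$. Next take $x\ne x_*$ in $\bigcup_m\la^{-m}J$, close to $x_*$. Put $y=\la^nx$ and let $n\to\infty$. We get $|g'(x)|^{it}=1$. By Theorem~\ref{McM}(b) this holds on an open set, which is impossible. So $\cF(0)$ is injective.
\end{proof}

\begin{lem}\label{barrier}
Let $\de=\de_*$. Every nonzero harmonic function $u\ge0$ satisfies $u\ge c\psi$ near $0$, for some $c>0$. In particular $B_b$ contains no nonzero harmonic function.
\end{lem}

\begin{proof}
By Lemma~\ref{harm} there is $m\ge1$ such that $u$ is bounded away from zero on $\supp\chi_m\sm\{0\}$. For $0<\eta\le1$ put $v_\eta=\chi_m\cdot(\psi+\psi_b-\eta\dot\psi)$, in the notation of \eqref{psi}. The functions $\psi$ and $\dot\psi$ are fixed by $\cT_{\de_*}$. So, as in the proof of Proposition~\ref{fred},
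$$
\cM v_\eta-v_\eta=(e^{\cP(\de_*,b)}-1)\psi_b+O(|z|^{\alpha-b^+})\qquad(z\to0),
$$
uniformly in $\eta$. Since $\cP(\de_*,b)>0$ and $b^+-\alpha<b$, this is nonnegative on a disc $|z|<r_0$ independent of $\eta$.

Choose $C$, independent of $\eta$, with $v_\eta\le Cu$ outside that disc. Then $\max(v_\eta-Cu,0)$ is subharmonic. It vanishes near $0$, because $\dot\psi/\psi\to+\infty$. By Lemma~\ref{max} it is zero. Letting $\eta\to0$ gives $\psi\le Cu$ near $0$. The last assertion follows from \eqref{sign}.
\end{proof}

\begin{thm}\label{sing}
Put $\beta=0$ if $\de>\de_*$. If $\de=\de_*$, put $\beta=1/2$ when $k\ge1$ and $\beta=3/2$ when $k=0$. There are holomorphic functions $G,H$ near $\de$, with values in the operators from $B_b$ to $B_{b^+}$, such that
$$
R(s)=(s-\de)^{\beta-1}G(s)+H(s),\qquad G(\de)\phi=\de\,\Gamma(1-\beta)\,\nu(\phi)\,u_0 .
$$
Here $\nu$ is a positive functional with $\nu(1)=1$, and $u_0\ge0$ is harmonic and positive at all good points.
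\end{thm}

\begin{proof}
If $k\ge1$, then $R_{-k}$ is positive with harmonic range, and $u:=R_{-k}1\ne0$ by Lemma~\ref{harm}(c).

\emph{Case 1: $\de>\de_*$.} Here $\rho(\de,\bar a)=1$. Suppose that $I-\cM$ is invertible on $B_{\bar a}$. Its inverse is positive, so $v=(I-\cM)^{-1}|z|^{-\bar a}$ satisfies $|z|^{-\bar a}\le v\le C|z|^{-\bar a}$ and $\cM v\le(1-1/C)v$. This gives $\rho(\de,\bar a)<1$, a contradiction. By Proposition~\ref{fred}, $k\ge1$. By \eqref{sign}, $R_{-k}$ has rank one.

Let $\dot\cM=\partial_s\cM_s|_{s=\de}$. The functional $\nu_0$ from Lemma~\ref{max} satisfies $\nu_0\circ\cM=\nu_0$ and $\nu_0(u)>0$. Also $u\log|z|\in B_b$, since the kernel does not depend on $b$. The second bound in \eqref{inner1} gives
$$
N\nu_0(\dot\cM u)=\nu_0\big(\partial_s\cM_s^Nu|_{s=\de}\big)\le\nu_0(u)\log(C\theta^N)+\nu_0\big(\cM^N(u\log|z|)\big)-\nu_0(u\log|z|).
$$
The last two terms cancel, so $\nu_0(\dot\cM u)<0$. If $k\ge2$, the coefficient of $\ka^{1-k}$ in $(I-\cM_s)R(s)1=1$ gives $\dot\cM u=(I-\cM)R_{1-k}1$. Then $\nu_0(\dot\cM u)=0$, a contradiction. So $k=1$.

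\emph{Case 2: $\de=\de_*$ and $k\ge1$.} The range of $R_{-k}$ lies in $\C\psi+B_b$. By Lemma~\ref{barrier} it has dimension one, and $u\in c\psi+B_b$ with $c>0$.

Suppose that $k\ge2$. Since $\cM_s=\cM+O(\ka^2)$, the real function $u_1=R_{1-k}1$ is harmonic. It lies in $-c\dot\psi+\C\psi+B_b$. So for each $C>0$ the harmonic function $u_1+Cu$ is negative near $0$. Lemma~\ref{max}, applied to its positive part, gives $u_1+Cu\le0$ everywhere. This fails at $\xi$ for large $C$. So $k=1$.

\emph{Case 3: $\de=\de_*$ and $k=0$.} Since $\cM_s=\cM+O(\ka^2)$, the range of $R_1$ consists of harmonic functions. It lies in $\C\dot\psi+\C\psi+B_b$, and it meets $\C\psi+B_b$ only in $0$ because $\cF(0)$ is injective. So $R_1$ has rank at most one.

To see that $R_1\neq0$, expand $(I-\cM_s)\psi^\ka=v_0+\ka v_1+\cdots$ in $B_b$ and apply $R(s)$. The linear term is $R_1v_0+R_0v_1=-\dot\psi$. The range of $R_0$ is $\C\psi+B_b$, which does not contain $\dot\psi$. So $R_1v_0\ne0$.

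By \eqref{inner1}, every inner chain from $z$ has $e^{-\ell_N}\le C/|z|$. So for $v\ge0$ and $s>s'>\de$,
$$
R(s)v(z)\le(C/|z|)^{s-s'}R(s')v(z).
$$
Letting $s'\to\de$ gives $R(s)v(z)\le(1+O(\ka^2))R_0v(z)$. Hence $-R_1$ is positive, and $R_11\ne0$ by Lemma~\ref{harm}(c).

\emph{Conclusion.} In Case~1, $\ka=s-\de$. In Cases~2 and~3, \eqref{curve} shows that $\ka$ is a holomorphic function of $\sqrt{s-\de}$, with positive derivative at $0$. Separating even and odd powers gives the stated form of $R(s)$. The operator $G(\de)$ is a positive multiple of $R_{-1}$ in Cases~1 and~2, and of $R_1$ in Case~3. Since $\Gamma(-1/2)<0$, the operator $G(\de)/(\de\,\Gamma(1-\beta))$ is in each case positive and of rank one. It sends $1$ to a nonzero harmonic function $u_0\ge0$, which is positive at good points by Lemma~\ref{harm}.
\end{proof}

\begin{cor}\label{ident}
We have $\de=\de(f)$, $\de_*=\de(g)$ and $\beta=\beta(f)$. Moreover $\beta(g)=3/2$.
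\end{cor}

\begin{proof}
The series $\Xi(s)=R(s)1(\xi)$ converges for $\re s>\de$ and is singular at $\de$. So $\de=\de(f)$. By monotone convergence, $\Xi(\de)<\infty$ exactly when $\beta=3/2$.

Now take $f=g$. On $X^*$ the function $\psi-\cM^0_{\de_*}\psi$ is the sum of the terms of $\cT_{\de_*}\psi$ with negative level. The preimage near $\la^nx_*$, for one very negative $n$, shows that this sum is at least some $c>0$. Hence $\rho(\de_*,a_*)\le1$ and $\sum_N(\cM^0_{\de_*})^N1\le\psi/c$. So $\de(g)=\de_*$ and the Poincar\'e series of $g$ converges there.
\end{proof}

\section{Asymptotics of Preimages; Proof of Theorem~\ref{A}}\label{s:mult}

\begin{thm}[Delange]\label{taub}
Let $\mu$ be a positive measure on $\R$ whose support is bounded below. Suppose that $\int e^{-st}d\mu(t)$ converges for $\re s>\de>0$ and continues holomorphically to all non-real points with $\re s=\de$. Suppose that near $\de$ it equals $(s-\de)^{\beta-1}G(s)+H(s)$, with $G,H$ holomorphic, $G(\de)\ne0$ and $\beta\in\{0,1/2,3/2\}$. Then
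$$
\mu((-\infty,T])\sim\frac{G(\de)}{\de\,\Gamma(1-\beta)}\,e^{\de T}T^{-\beta}.
$$
\end{thm}

For $\beta=0$ and $\beta=1/2$ this is \cite[Th\'eor\`eme III]{De}. For $\beta=3/2$, translate the support into $(0,\infty)$ and apply the case $\beta=1/2$ to $t\,d\mu(t)$, whose transform is minus the derivative of that of $\mu$. Then integrate by parts and use $\Gamma(-1/2)=-2\Gamma(1/2)$.

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\phi>0$ be smooth on $X$, so that $\phi\in B_0$. By \eqref{poincare}, Proposition~\ref{nonreal} and Theorems~\ref{sing} and~\ref{taub},
\begin{equation}\label{count}
\lim_{T\to\infty}e^{-\de T}T^\beta\sum_{\ell(y)\le T}\phi(y)=u_0(\xi)\,\nu(\phi).
\end{equation}
On smooth functions the positive functional $\nu$ is given by a probability measure on $X$, which we also call $\nu$. By linearity and approximation, \eqref{count} holds for all continuous $\phi$. Only finitely many preimages of $\xi$ lie outside a given neighborhood of $J$, so $\nu(J)=1$.

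It remains to show that $m=h_*\nu$ is $\de$-conformal. Let $O$ be a small disc on which $f$ is injective and $e^{l_1}\le|f'|\le e^{l_2}$. Apart from the base point, $f$ maps the preimages in $O$ bijectively to those in $f(O)$, and it lowers their weights by an amount in $[l_1,l_2]$. So \eqref{count} gives
$$
e^{\de l_1}m(E)\le m(f(E))\le e^{\de l_2}m(E)\qquad\text{for Borel }E\subset O .
$$
Shrinking the discs shows that $f$ has Jacobian $|f'|^\de$ away from its critical point. For a disc $O$ about the critical point, the same comparison gives $m(f(O))\le\sup_O|f'|^\de$. So the critical value is not an atom, and $m$ is conformal. By Theorem~\ref{AL}, $m=m_\de$. The theorem follows from weak convergence, with $C(\xi)=u_0(\xi)$.
\end{proof}

\section{Asymptotics of Areas; Proof of Theorem~\ref{B}}\label{s:area}

Bounded distortion alone would give Theorem~\ref{B} only up to constants. To obtain a limit we freeze the first $j$ steps of each chain and then let $j\to\infty$, as is done for diameters in \cite{PU}.

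\begin{proof}[Proof of Theorem~\ref{B}]
Let $D(z)=\dist(h(z),J(f))$ be the Euclidean distance, and let $dA$ be the pullback of area by $h$. Fix a smooth $\phi>0$ on $X$ and put
$$
\Omega(T):=\int_{\{z\in X:\,D(z)\ge e^{-T}\}}\phi\,D^{-2}\,dA .
$$
The sets $g^{-k}(F)$, $k\ge0$, partition $X\sm J$. Change of variables and Lemma~\ref{conn}(b) give
$$
\Omega(T)=\int_F\ \sum W\,\phi(z_N)\,e^{-2\ell_N}D(z_N)^{-2}\,\mathbf 1_{\{D(z_N)\ge e^{-T}\}}\ dA(z_0),
$$
where the sum is over all inner chains from $z_0$.

Fix a large $j$. For chains from $F$ of length at most $j$, the levels are bounded, by \eqref{onestep}. So their points stay in a compact subset of $X\sm J$, and they contribute $O_j(1)$ to $\Omega(T)$.

Consider a chain of length $N\ge j$. The inverse branch of an iterate of $f$ which sends $h(z_j)$ to $h(z_N)$ is univalent on a Euclidean disc of radius $c|h(z_j)|$ about $h(z_j)$. It preserves both $J(f)$ and its complement. By \eqref{inner1}, $D(z_j)/|h(z_j)|\to0$ uniformly as $j\to\infty$. Koebe's theorem therefore gives numbers $\eta_j\to0$ with
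\begin{equation}\label{koebe}
\big|\log D(z_N)-\log D(z_j)+\ell_N-\ell_j\big|\le\eta_j .
\end{equation}

Define a measure $\mu_j$ on $\R$ as follows. Each inner chain of length $N\ge j$ puts the mass $W\phi(z_N)e^{-2\ell_j}D(z_j)^{-2}$ at the point $\ell_N-\ell_j-\log D(z_j)$, and we integrate over $z_0\in F$. By \eqref{inner1} the support is bounded below. By \eqref{koebe},
$$
e^{-2\eta_j}\mu_j((-\infty,T-\eta_j])\le\Omega(T)\le e^{2\eta_j}\mu_j((-\infty,T+\eta_j])+O_j(1).
$$
The Laplace transform of $\mu_j$ is
$$
\int_F\ \sum_{\text{length }j}W\,e^{-2\ell_j}D(z_j)^{s-2}\,\big(R(s)\phi\big)(z_j)\ dA(z_0).
$$
This is an entire family of bounded functionals applied to $R(s)\phi$. Put
$$
C_j:=\int_F\ \sum_{\text{length }j}W\,e^{-2\ell_j}D(z_j)^{\de-2}\,u_0(z_j)\ dA(z_0).
$$
Then $C_j>0$, since $\cM^ju_0=u_0>0$ on $F$. Proposition~\ref{nonreal} and Theorems~\ref{sing} and~\ref{taub} give $\mu_j((-\infty,T])\sim C_j\nu(\phi)e^{\de T}T^{-\beta}$.

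So the upper and lower limits of $\Omega(T)e^{-\de T}T^\beta$ both lie within a factor $e^{(2+\de)\eta_j}$ of $C_j\nu(\phi)$. In particular they are positive and finite. Letting $j\to\infty$ shows that they are equal, and that $C_j$ tends to a limit $C_\infty\in(0,\infty)$. Thus
$$
\Omega(T)\sim C_\infty\,\nu(\phi)\,e^{\de T}T^{-\beta}.
$$

Finally,
$$
\int_{\{0<D<e^{-T}\}}\phi\,dA=\int_{(T,\infty)}e^{-2t}\,d\Omega(t).
$$
Integrate by parts. If $\de<2$, the result is asymptotic to $\frac{\de}{2-\de}C_\infty\nu(\phi)e^{-(2-\de)T}T^{-\beta}$. If $\de=2$, finiteness of the area forces $\beta=3/2$, and the result is asymptotic to $4C_\infty\nu(\phi)T^{-1/2}$. Since $h_*\nu=m_\de$, the theorem follows from weak convergence.
\end{proof}

\part{Examples}

\section{The Three Exponents in a Hybrid Class; Proof of Theorem~\ref{C}}

\begin{proof}[Proof of Theorem~\ref{C}]
We have $\beta(g)=3/2$ by Corollary~\ref{ident}. Suppose that $\de(g)<2$. By Theorem~\ref{AL}, the hybrid class contains a map $f$ with $\de(f)>\de(g)$, that is, with $\beta(f)=0$.

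Let $\mu$ be the Beltrami coefficient of the conjugacy $h$ from $g$ to $f$. For $t$ in a disc $\mathbb D'$ of radius slightly larger than one, let $h^t$ be the quasiconformal map with coefficient $t\mu$ which fixes $0$ and $1$. The maps $f_t=h^t\circ g\circ(h^t)^{-1}$, $0\le t\le1$, form a path in the hybrid class from $g$ to an affine conjugate of $f$. Denote their data by $\varphi_n^t$ and $\cM^{(t)}_s$. We shall show that the sets $\{t:\beta(f_t)=0\}$ and $\{t:\beta(f_t)=3/2\}$ are open in $[0,1]$. They are disjoint and nonempty, so some $t$ must have $\beta(f_t)=1/2$.

First we make Lemma~\ref{weights} uniform in $t$. For $z\in V$ the functions
$$
t\longmapsto h^t(\la^nz)/h^t(\la^n)-z
$$
are holomorphic on $\mathbb D'$, and bounded uniformly in $n$ and $z$. By Theorem~\ref{McM}(c), for each $t$ they decay exponentially in $n$, uniformly in $z$. By Baire's theorem the rate and the constant are uniform on some subdisc. By the two constants theorem, the decay is then uniformly exponential on $[0,1]$. The proof of Lemma~\ref{weights} gives uniform exponential decay of $\varphi_n^t$ on $\la^nS$. Each $\varphi_n^t$ is continuous in $t$. So for some $\alpha'\in(0,a_*)$,
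\begin{equation}\label{cont}
\sup_{n\ge0}\ |\la|^{-\alpha'n}\sup_{\la^nS}|\varphi_n^t-\varphi_n^{t'}|\longrightarrow0\qquad\text{as }t\to t'\text{ in }[0,1].
\end{equation}

By \eqref{cont}, the number $\rho(\de_*,a_*)$ for $f_t$ is continuous in $t$. The condition $\beta(f_t)=0$ says that it exceeds one, so this condition is open.

Now let $\beta(f_{t'})=3/2$, and take $b>a_*-\alpha'$ in Proposition~\ref{fred}. The function $v=R_0|z|^{-b}$ for $f_{t'}$ satisfies
$$
0\le v\le C|z|^{-a_*},\qquad v-\cM^{(t')}_{\de_*}v=|z|^{-b}.
$$
By \eqref{cont}, $|(\cM^{(t)}_{\de_*}-\cM^{(t')}_{\de_*})v|\le o(1)|z|^{\alpha'-a_*}$ as $t\to t'$. So for $t$ near $t'$ we have $v-\cM^{(t)}_{\de_*}v\ge\frac12|z|^{-b}\ge c>0$. Hence $\sum_N(\cM^{(t)}_{\de_*})^N1\le v/c$. By Lemma~\ref{conn}(b), the Poincar\'e series of $f_t$ converges at $\de_*$, and so $\beta(f_t)=3/2$.
\end{proof}

\begin{rem}
Let $\beta(f)=1/2$. The hyperbolic dimension cannot increase under renormalization, and it is at least $\de(g)$ on the hybrid class of $g$. So all renormalizations of $f$ have the same hyperbolic dimension, although the Poincar\'e series of $f$ diverges at its critical exponent. Thus the drop of dimension, shown in \cite{AL1} to be sufficient for divergence, is not necessary.
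\end{rem}

\end{document}
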